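\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\Cst}{\mathrm C^*}
\newcommand*{\K}{\mathrm K}
\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\id}{\mathrm{id}}
\newcommand*{\A}{\mathcal A}
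\newcommand*{\Gen}{\mathcal S}
\newcommand*{\E}{\mathcal E}
\newcommand*{\F}{\mathcal F}
\newcommand*{\M}{\mathcal M}
\newcommand*{\Hils}{\mathcal H}
\newcommand*{\Toep}{\mathcal T}
\newcommand*{\CP}{\mathcal O}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\braket}[2]{\langle#1\,|\,#2\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Partial product systems and amalgamated free products]
{K-theory for partial product systems and amalgamated free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove an Oka principle: a \(\Cst\)-algebra has the same K-theory
  as a closed subalgebra if its representations may be compressed, on
  a generating set, to the invariant subspaces of the subalgebra.  We
  deduce that the Toeplitz algebra of a weak partial product system
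  has the K-theory of its coefficient algebra, and we get a
  Pimsner--Voiculescu sequence for arbitrary circle actions.  The same
  principle proves Cuntz's conjecture on the K-theory of full
  amalgamated free products, for arbitrary inclusions.  We show that
  the bivariant form of this conjecture is false.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Pimsner~\cite{Pimsner} proved that the Toeplitz algebra of a
\(\Cst\)-correspondence is KK-equivalent to its coefficient algebra.
This gives the exact sequence for the K-theory of a Cuntz--Pimsner
algebra, which Katsura~\cite{Katsura} extended to all correspondences.
It contains the sequences of Pimsner--Voiculescu~\cite{PV} and
Exel~\cite{Exel} for automorphisms and partial automorphisms.
By~\cite{AEE}, it applies to any semi-saturated circle action.  There
are also results for other monoids, obtained by iterating Pimsner's
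theorem~\cite{Fletcher} or from the Baum--Connes conjecture~\cite{Li}.

Meyer and Mukherjee~\cite{MM} introduced partial product systems, which
bring all circle actions into this framework.  They constructed their
Toeplitz algebras and covariance algebras and studied gauge-invariant
ideals, but not K-theory.  Pimsner's proof deforms a representation by
deforming its part of degree one.  This is no longer possible.  The
multiplication maps of a partial product system are isometries that
may lack adjoints, so there need not be any module of free generators.
For a \emph{weak} partial product system, even the creation operators
may lack adjoints.  Then the Fock module does not give a Kasparov
cycle.

The lack of a Fock module is also the difficulty in a much older
problem.  Let \(A_1\) and~\(A_2\) be \(\Cst\)-algebras with a common
\(\Cst\)-subalgebra~\(B\).  Cuntz~\cite{Cuntz} conjectured that there
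is a Mayer--Vietoris sequence for the K-theory of the full amalgamated
free product \(A_1*_BA_2\) (see also \cite[10.11.11]{Blackadar:K} and
the introduction of~\cite{Thomsen}).  He proved this when both algebras
retract onto~\(B\).  Germain \cite{Germain:Full,Germain:Amalgamated}
studied the bivariant form of the conjecture and proved further cases.
Thomsen~\cite{Thomsen} proved it in KK-theory when there are
conditional expectations \(A_k\to B\) or all three algebras are
nuclear.  He proved it in E-theory when there are sequences of
completely positive contractions \(A_k\to B\) that converge to the
identity map on~\(B\).  Hasegawa~\cite{Hasegawa} and
Fima--Germain~\cite{FG} treated reduced free products as well, again
with conditional expectations.  As far as we know, the general case
has remained open.

This article solves both problems through one principle, which
involves only representations on Hilbert spaces.  We call a bounded
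homomorphism between Banach algebras a \emph{K-equivalence} if it
induces isomorphisms on the topological K-groups \(\K_0\) and~\(\K_1\).

\begin{definition}
  \label{def:compression}
  Let~\(D\) be a \(\Cst\)-algebra and let \(\A\subseteq D\) be a closed
  subalgebra, which need not be self-adjoint.  The inclusion has the
  \emph{compression property} if there is a subset~\(\Gen\) with
  \(\A\subseteq\Gen\subseteq D\) that generates~\(D\) as a
  \(\Cst\)-algebra and satisfies the following.  For any representation
  \(\pi\colon D\to\Bound(\Hils)\) and any closed \(\pi(\A)\)-invariant
  subspace \(L\subseteq\Hils\), there is a representation
  \(\pi_L\colon D\to\Bound(L)\) with
  \begin{equation}
    \label{eq:compression}
    \pi_L(s)=P_L\pi(s)|_L\qquad\text{for all }s\in\Gen.
  \end{equation}
  Here~\(P_L\) is the orthogonal projection onto~\(L\).
\end{definition}

\begin{theorem}
  \label{the:Oka}
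  An inclusion with the compression property is a K-equivalence.
\end{theorem}

For instance, the restriction of an isometry to an invariant subspace
is again an isometry.  So the inclusion of the disc algebra into the
classical Toeplitz algebra has the compression property.  Its inclusion
into~\(\Cont(\T)\) is not a K-equivalence and so lacks this property.
We call Theorem~\ref{the:Oka} an Oka principle because, like the
results in~\cite{Bost}, it compares the K-theory of ``holomorphic'' and
``continuous'' elements.  It implies that any operator algebra has the
same K-theory as its maximal \(\Cst\)-algebra.  It also applies to the
Toeplitz algebras whose definitions we recall in
Section~\ref{sec:Toeplitz}:

\begin{theorem}
  \label{the:Toeplitz}
  Let~\(\E\) be a weak partial product system over~\(\N\) with
  coefficient algebra~\(A\).  Let~\(\Toep^{\mathrm w}\) be the universal
  \(\Cst\)-algebra for its weak representations.  Then
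  \(A\to\Toep^{\mathrm w}\) is a K-equivalence.  If~\(\E\) is a partial
  product system with Toeplitz algebra~\(\Toep\), then \(A\to\Toep\) is
  a K-equivalence as well.  The latter map is a KK-equivalence if all
  fibres of~\(\E\) are separable.
\end{theorem}

We use this to get an exact sequence for each covariance algebra of a
partial product system.  For circle actions, it reads as follows.

\begin{theorem}
  \label{the:circle}
  Let~\(B\) be a \(\Cst\)-algebra with a continuous circle action and
  let~\(B_n\) for \(n\in\Z\) be its spectral subspaces.  Let
  \(J_n\subseteq B_0\) be the closed linear span of \(B_kB_k^*\) for
  \(1\le k\le n\).  There is a cyclic exact sequence
  \[
    \dotsb\to\K_i(H)\to\K_i(B_0)\to\K_i(B)\to\K_{i-1}(H)\to\dotsb,
  \]
  where~\(H\) is the closure of an increasing union of ideals~\(H_n\)
  with \(H_0=0\), such that \(H_n/H_{n-1}\) is Morita equivalent to
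  \(J_n/J_{n-1}\) for all \(n\ge1\).  If~\(B\) is separable, then there
  are such sequences in both variables of KK-theory.
\end{theorem}

If the action is semi-saturated, then \(J_n=J_1\) for all \(n\ge1\), and
we recover the known sequence.  In general, \(H\) is built from the same
pieces as the covariance ideal \(\overline{\bigcup J_n}\), but they are
glued differently.  We show by an example that~\(H\) cannot be replaced
by the covariance ideal.

Our main application uses Theorem~\ref{the:Oka} for a self-adjoint
subalgebra~\(\A\).  It confirms Cuntz's conjecture.

\begin{theorem}
  \label{the:Cuntz}
  Let \(\iota_k\colon B\to A_k\) for \(k=1,2\) be injective
  \(^*\)-homomorphisms between arbitrary \(\Cst\)-algebras.  There is a
  natural cyclic exact sequence
  \[
    \dotsb\to\K_i(B)\xrightarrow{(\iota_{1*},-\iota_{2*})}
    \K_i(A_1)\oplus\K_i(A_2)\to\K_i(A_1*_BA_2)\to\K_{i-1}(B)\to\dotsb,
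  \]
  where the second map is the sum of the canonical maps.
\end{theorem}

More precisely, we prove that the canonical map from the mapping cone of
\(B\to A_1\oplus A_2\) to the suspension of \(A_1*_BA_2\) is a
K-equivalence.  We also give an example with separable, nuclear \(A_1\)
and~\(A_2\) where this map is not invertible in KK-theory or in
E-theory.  So the bivariant results mentioned above do need some extra
assumption, and Theorem~\ref{the:Cuntz} cannot be proved by constructing
an inverse Kasparov cycle.

\section{An Oka principle}
\label{sec:Oka}

In this section, we prove Theorem~\ref{the:Oka}.  We show that any class
in \(\K_1(D)\) is represented by a matrix over~\(\Gen\).  Then we attach
to such a matrix a non-empty convex set of invertible matrices
over~\(\A\).

Several ideas here have older sources.  Classes of representations that
are closed under restriction to invariant subspaces are the basis of
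Agler's model theory~\cite{Agler}.  Lemma~\ref{lem:linearise} is
Higman's linearisation trick~\cite{Higman}; linearisation is also a key
step in the Atiyah--Bott proof of Bott periodicity~\cite{AB}.
Lemma~\ref{lem:key} is an abstract relative of the Widom--Devinatz
criterion for invertibility of Toeplitz operators (see~\cite{Devinatz})
and of the certificates for invertible linear pencils in~\cite{HKMV}.

We use the basic properties of K-theory for complex Banach algebras
in~\cite{Blackadar:K}.  The inclusion of a full hereditary
\(\Cst\)-subalgebra is a K-equivalence, also without separability (see
\cite[Appendix~B]{Katsura}).  Representations of \(\Cst\)-algebras are
\(^*\)-representations and may be degenerate.  We write~\(D^+\) for the
algebra obtained by adjoining a new unit to~\(D\).  We write \(x>0\)
if~\(x\) is positive and invertible, and \(\RE x\defeq(x+x^*)/2\).  If
\(\RE x>0\), then~\(x\) is invertible.

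Both sides of~\eqref{eq:compression} are linear and contractive in~\(s\)
and compatible with adjoints.  So we may assume that~\(\Gen\) is a
closed, self-adjoint subspace.  We call the inclusion \emph{unital}
if~\(D\) has a unit that belongs to~\(\A\).  Then it suffices to check
the compression property for unital representations.  Indeed, an
invariant subspace is the direct sum of \(\pi(1)L\) and \((1-\pi(1))L\),
and we may let~\(D\) act by zero on the second summand.  For a unital
inclusion, \(\pi_L\) is unital whenever~\(\pi\) is.

Representations of~\(D\) are equivalent to unital representations
of~\(D^+\).  So the compression property passes from \(\A\subseteq D\)
to \(\A^+\subseteq D^+\).  Since K-theory is split exact, it suffices to
prove Theorem~\ref{the:Oka} for unital inclusions.  From now on, we fix
a unital inclusion \(\A\subseteq D\) with the compression property for a
closed, self-adjoint subspace~\(\Gen\).

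\begin{lemma}
  \label{lem:tensor}
  The inclusions \(\Mat_n(\A)\subseteq\Mat_n(D)\) and
  \(\Cont(\T,\A)\subseteq\Cont(\T,D)\) have the compression property for
  the subspaces \(\Mat_n(\Gen)\) and \(\Cont(\T,\Gen)\), respectively.
\end{lemma}

\begin{proof}
  Let~\(N\) be \(\Mat_n(\C)\) or \(\Cont(\T)\).  Let~\(\pi\) be a unital
  representation of \(N\otimes D\) and let~\(L\) be a closed subspace
  that is invariant under \(\pi(N\otimes1)\) and \(\pi(1\otimes\A)\).
  There is a representation~\(\sigma\) of~\(D\) on~\(L\) with
  \(\sigma(s)=P_L\pi(1\otimes s)|_L\) for \(s\in\Gen\).  Since~\(N\) is
  self-adjoint, \(P_L\) commutes with \(\pi(N\otimes1)\).  Hence
  \(\sigma(\Gen)\) commutes with \(\pi(N\otimes1)|_L\), and then so does
  \(\sigma(D)\).  Since~\(N\) is nuclear, these commuting
  representations combine to a representation of \(N\otimes D\).  It
  satisfies~\eqref{eq:compression} on \(f\otimes s\) for \(f\in N\),
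  \(s\in\Gen\), and hence on the closed linear span of these elements.
\end{proof}

\begin{lemma}
  \label{lem:inverse}
  If \(a\in\A\) is invertible in~\(D\), then \(a^{-1}\in\A\).
\end{lemma}

\begin{proof}
  Let~\(f\) be a bounded linear functional on~\(D\) that vanishes
  on~\(\A\).  Write \(f(d)=\braket{\eta}{\pi(d)\xi}\) with a unital
  representation~\(\pi\) and vectors \(\xi,\eta\).  The invariant
  subspace \(L\defeq\overline{\pi(\A)\xi}\) contains~\(\xi\) and is
  orthogonal to~\(\eta\).  The operator \(\pi(a)|_L=\pi_L(a)\) is
  invertible on~\(L\).  Thus \(\pi(a^{-1})\xi\in L\) and so
  \(f(a^{-1})=0\).  Now the Hahn--Banach Theorem gives \(a^{-1}\in\A\).
\end{proof}

\begin{lemma}
  \label{lem:key}
  Let \(s\in\Mat_n(\Gen)\) be invertible in \(\Mat_n(D)\).  The set
  \[
    U(s)\defeq\{a\in\Mat_n(\A):\RE(a^*s)>0\}
  \]
  is convex and non-empty.  Each \(a\in U(s)\) is invertible in
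  \(\Mat_n(\A)\) and satisfies \([a]=[s]\) in \(\K_1(D)\).
\end{lemma}

\begin{proof}
  We may assume \(n=1\) by Lemma~\ref{lem:tensor}.  Convexity is clear.
  Assume that \(U(s)\) is empty.  Then the real subspace
  \(\{\RE(a^*s):a\in\A\}\) in the self-adjoint part of~\(D\) is disjoint
  from the open convex cone \(\{x:x>0\}\).  The Hahn--Banach Theorem
  gives a continuous real functional that vanishes on the subspace and
  is strictly positive on the cone.  A multiple of it extends to a
  state~\(\varphi\) on~\(D\), and \(\RE\varphi(a^*s)=0\) for all
  \(a\in\A\).  Replacing~\(a\) by~\(\mathrm ia\), we get
  \(\varphi(a^*s)=0\) for all \(a\in\A\).

  Let~\(\pi\) be the GNS representation of~\(\varphi\), with cyclic unit
  vector~\(\xi\).  Let \(L\defeq\overline{\pi(\A)\xi}\).  Then
  \(\xi\in L\) and \(\pi(s)\xi\perp L\).  So \(\pi_L(s)\xi=0\)
  by~\eqref{eq:compression}.  This is impossible because~\(s\) is
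  invertible and~\(\pi_L\) is unital.  Thus \(U(s)\neq\emptyset\).

  Let \(a\in U(s)\).  All elements~\(x\) on the line segment from~\(a^*s\)
  to~\(1\) satisfy \(\RE x>0\) and are therefore invertible.  Hence~\(a\)
  is invertible in~\(D\) and \([a^*]+[s]=0\) in \(\K_1(D)\).  Since
  \(a^*a>0\), we also have \([a^*]+[a]=0\).  So \([a]=[s]\).  Finally,
  \(a^{-1}\in\A\) by Lemma~\ref{lem:inverse}.
\end{proof}

\begin{lemma}
  \label{lem:linearise}
  Let~\(R\) be a unital algebra and \(W\subseteq R\) a linear subspace.
  Let \(x,y\in\Mat_n(R)\).  Assume that each entry of~\(y\) is a sum of
  non-empty products of elements of~\(W\).  Then there are \(m\ge n\) and
  \(z\in\Mat_m(W)\) such that \((x\oplus1_{m-n})+z\) is obtained from
  \((x+y)\oplus1_{m-n}\) by multiplying with elementary matrices on the
  left and right.
\end{lemma}

\begin{proof}
  Write the entries of~\(y\) as such sums.  Give a product of \(k\)
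  factors the weight \(k-1\).  We use induction on the total weight.  If
  it is zero, take \(z=y\).  Otherwise, some entry contains a summand
  \(w_1\dotsm w_k\) with \(k\ge2\).  Let~\(y'\) be~\(y\) with this
  summand removed.  Then \(y=y'+bc\) for a column~\(b\) and a row~\(c\)
  whose only non-zero entries are \(w_1\) and \(w_2\dotsm w_k\),
  respectively.  We have
  \[
    \begin{pmatrix}1&b\\0&1\end{pmatrix}
    \begin{pmatrix}x+y&0\\0&1\end{pmatrix}
    \begin{pmatrix}1&0\\-c&1\end{pmatrix}
    =\begin{pmatrix}x&0\\0&1\end{pmatrix}
    +\begin{pmatrix}y'&b\\-c&0\end{pmatrix}.
  \]
  The last matrix has smaller total weight than~\(y\).  So the induction
  hypothesis applies to the two matrices on the right.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:Oka}}]
  We first show that \(\K_1(\A)\to\K_1(D)\) is surjective.  The algebra
  generated by~\(\Gen\) is dense in~\(D\).  So any class in \(\K_1(D)\)
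  is represented by an invertible matrix~\(y\) with entries in this
  algebra.  Lemma~\ref{lem:linearise} for \(x=0\) and \(W=\Gen\) gives an
  invertible matrix \(s\in\Mat_m(\Gen)\) with \([s]=[y]\).  This class
  comes from \(\K_1(\A)\) by Lemma~\ref{lem:key}.

  Next we prove injectivity.  Let \(s\in\Mat_m(\Gen)\) be invertible in
  \(\Mat_m(D)\).  Since \(U(s)\) is a non-empty convex set of invertible
  elements of \(\Mat_m(\A)\), it determines a class
  \(\nu(s)\in\K_1(\A)\).  If \(a\in U(s)\), then \(a\in U(s')\) for all
  \(s'\in\Mat_m(\Gen)\) close to~\(s\).  So~\(\nu\) is locally constant.
  If~\(s\) is an invertible element of \(\Mat_m(\A)\), then \(s\in U(s)\)
  and so \(\nu(s)=[s]\).

  Now let \(a\in\Mat_n(\A)\) be invertible with trivial class in
  \(\K_1(D)\).  After increasing~\(n\), there is an invertible
  \(w\in\Mat_n(\Cont([0,1],D))\) with \(w(0)=a\) and \(w(1)=1\).  Let
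  \(x(t)\defeq(1-t)a+t\) and \(W\defeq\Cont_0((0,1),\Gen)\).  The algebra
  generated by~\(W\) is dense in \(\Cont_0((0,1),D)\), which contains the
  entries of \(w-x\).  So there is a matrix~\(y\) over this algebra such
  that \(x+y\) is invertible.  Lemma~\ref{lem:linearise} gives a
  continuous path of invertible matrices
  \[
    s(t)=(x(t)\oplus1)+z(t)\in\Mat_m(\Gen)
  \]
  with \(z(0)=z(1)=0\).  Thus \([a]=\nu(s(0))=\nu(s(1))=0\) in
  \(\K_1(\A)\).

  So any unital inclusion with the compression property induces an
  isomorphism on~\(\K_1\).  This applies to
  \(\Cont(\T,\A)\subseteq\Cont(\T,D)\) by Lemma~\ref{lem:tensor}.  Bott
  periodicity gives a natural isomorphism
  \(\K_1(\Cont(\T,R))\cong\K_1(R)\oplus\K_0(R)\) for Banach
  algebras~\(R\).  Hence \(\K_0(\A)\to\K_0(D)\) is an isomorphism as
  well.
\end{proof}

The \emph{maximal \(\Cst\)-algebra} \(\Cst_{\max}(\A)\) of an operator
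algebra~\(\A\) is generated by a copy of~\(\A\), and any completely
contractive homomorphism \(\A\to\Bound(\Hils)\) extends to a
representation of it (see~\cite{Blecher}).

\begin{corollary}
  The inclusion \(\A\to\Cst_{\max}(\A)\) is a K-equivalence for any
  operator algebra~\(\A\).
\end{corollary}

\begin{proof}
  A completely contractive homomorphism remains so when restricted to an
  invariant subspace.  This is the compression property for \(\Gen=\A\).
\end{proof}

\section{The Toeplitz algebra}
\label{sec:Toeplitz}

In this section, we prove Theorem~\ref{the:Toeplitz}.  The statements
about K-theory follow quickly from the Oka principle.  The
KK-equivalence needs a separate argument, which uses the Fock module.

We recall the definitions from~\cite{MM}.  A \emph{weak partial product
system} consists of correspondences~\(\E_n\) over~\(A\) for \(n\in\N\),
with \(\E_0=A\), and associative, isometric bimodule maps
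\(\E_n\otimes_A\E_m\to\E_{n+m}\), \(x\otimes y\mapsto xy\), which are
given by the bimodule structure if \(n=0\) or \(m=0\).  The left actions
may be degenerate.  A \emph{weak representation} in a \(\Cst\)-algebra is
a family of linear maps~\(\omega_n\) on~\(\E_n\) with
\begin{equation}
  \label{eq:weak_rep}
  \omega_n(x)\omega_m(y)=\omega_{n+m}(xy),\qquad
  \omega_n(x)^*\omega_n(x')=\omega_0(\braket{x}{x'})
\end{equation}
for \(x,x'\in\E_n\), \(y\in\E_m\).  Then~\(\omega_0\) is a
\(^*\)-homomorphism and all~\(\omega_n\) are contractive.  So there is a
universal \(\Cst\)-algebra~\(\Toep^{\mathrm w}\) for weak
representations.

Let \(\F\defeq\bigoplus_{n\in\N}\E_n\) and let~\(S_n(x)\) be left
multiplication by \(x\in\E_n\) on~\(\F\).  If~\(A\) acts faithfully on a
Hilbert space~\(\Hils\), then the operators \(S_n(x)\otimes1\) on the
Hilbert space \(\F\otimes_A\Hils\) form a weak representation that is
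faithful on~\(A\).  So \(A\to\Toep^{\mathrm w}\) is injective.

The system is a \emph{partial product system} if all~\(S_n(x)\) are
adjointable on~\(\F\) and the relation
\begin{equation}
  \label{eq:rep}
  \omega_n(x)^*\omega_m(y)=\omega_{m-n}(S_n(x)^*y)
  \qquad\text{for }m>n,\ x\in\E_n,\ y\in\E_m
\end{equation}
holds for \(\omega_n=S_n\).  Then a \emph{representation} is a weak
representation that satisfies~\eqref{eq:rep}.  The \emph{Toeplitz
algebra}~\(\Toep\) is universal for representations.  It acts faithfully
on~\(\F\) by \cite[Theorem~4.6]{MM}, and we view the
spaces~\(\E_n\) as subspaces of~\(\Toep\).

\begin{proposition}
  \label{pro:Toeplitz_K}
  Let~\(D\) be~\(\Toep^{\mathrm w}\) for a weak partial product system
  or~\(\Toep\) for a partial product system.  Then \(A\to D\) is a
  K-equivalence.
\end{proposition}

\begin{proof}
  Let \(\A\subseteq D\) be the closed linear span of the images of
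  the~\(\E_n\).  This is a subalgebra that generates~\(D\).  If a closed
  subspace~\(L\) is invariant under two operators \(X\) and~\(Y\), then
  \[
    (X|_L)(Y|_L)=(XY)|_L,\qquad (X|_L)^*(Y|_L)=P_LX^*Y|_L.
  \]
  Hence the relations \eqref{eq:weak_rep} and~\eqref{eq:rep} survive
  restriction to a subspace that is invariant under all
  \(\omega_n(\E_n)\).  So \(\A\subseteq D\) has the compression property
  for \(\Gen=\A\).  It is a K-equivalence by Theorem~\ref{the:Oka}.

  The relations are homogeneous.  So there is a gauge action~\(\gamma\)
  of~\(\T\) on~\(D\).  For \(0\le r<1\), let \(\gamma_r\colon D\to D\) be
  the average of~\(\gamma\) against the Poisson kernel.  This map is
  contractive and multiplies~\(\E_n\) by~\(r^n\).  So it restricts to an
  endomorphism of~\(\A\).  Let \(\gamma_1=\id\).  The map
  \(r\mapsto\gamma_r(a)\) is continuous on~\([0,1]\) for~\(a\) in a dense
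  subspace of~\(\A\) and hence for all \(a\in\A\).  And~\(\gamma_0\)
  retracts~\(\A\) onto~\(A\).  So \(A\to\A\) is a homotopy equivalence of
  Banach algebras.
\end{proof}

The following proposition finishes the proof of
Theorem~\ref{the:Toeplitz}.  The inverse KK-class is the one used by
Pimsner~\cite{Pimsner}.  We replace his homotopy by two homotopies that
do not refer to generators.

\begin{proposition}
  \label{pro:Toeplitz_KK}
  If~\(\E\) is a partial product system and all~\(\E_n\) are separable,
  then \(A\to\Toep\) is a KK-equivalence.
\end{proposition}

\begin{proof}
  By split exactness, it suffices to treat
  \(\iota\colon A^+\to\Toep^+\).  Let~\(C\) be a separable, unital
  \(\Cst\)-algebra.  Consider a countably generated Hilbert
  \(C\)-module~\(\M\), a unital \(^*\)-homomorphism
  \(\pi\colon\Toep^+\to\Bound(\M)\), and \(v\in\M\) with
  \(\braket{v}{v}=1\).  Let~\(q\) be the projection
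  \(|v\rangle\langle v|\).  Assume that \((1-q)\M\) is invariant under
  all \(\pi(\E_n)\).  As in the last proof, the maps
  \(x\mapsto\pi(x)(1-q)\) form a representation.  So there is a
  \(^*\)-homomorphism \(\pi^v\colon\Toep^+\to\Bound(\M)\) with
  \(\pi^v(x)=\pi(x)(1-q)\) for \(x\in\E_n\) and for \(x=1\).  The
  difference \(\pi-\pi^v\) is compact on these generators and hence
  everywhere.  So the pair \((\pi,\pi^v)\) defines a class
  \([\pi,v]\in\KK(\Toep^+,C)\).  Adding another representation as a
  direct summand does not change this class.  If~\(q\) commutes
  with~\(\pi\), then \([\pi,v]\) is the class of the
  \(^*\)-homomorphism \(\braket{v}{\pi(\cdot)v}\).

  Let \(\F^+\defeq A^+\oplus\bigoplus_{n\ge1}\E_n\), viewed as a Hilbert
  \(A^+\)-module.  The creation operators extend to~\(\F^+\) by
  \(S_n(x)1=x\) and still form a representation.  This gives a unital
  \(^*\)-homomorphism \(S\colon\Toep^+\to\Bound(\F^+)\) and a class
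  \(\beta\defeq[S,1]\in\KK(\Toep^+,A^+)\).  The projection onto~\(A^+\)
  commutes with \(S(A^+)\).  Hence \(\iota^*\beta=1_{A^+}\).  The class
  \(\iota_*\beta\) is \([S\otimes1,1\otimes1]\) on
  \(\F^+\otimes_{A^+}\Toep^+\).  We must show that it is
  \(1_{\Toep^+}\).

  For \(c\in[0,1]\), define an isometry~\(V_c\) on \(\ell^2(\N)\) by
  \[
    V_c\delta_0\defeq c\delta_0+\sqrt{1-c^2}\,\delta_1,\qquad
    V_c\delta_k\defeq\delta_{k+1}\quad\text{for }k\ge1.
  \]
  The maps \(\E_n\ni x\mapsto V_c^n\otimes x\) form a representation on
  \(\ell^2(\N)\otimes\Toep^+\).  Let~\(\pi_c\) be the resulting unital
  representation of~\(\Toep^+\).  It depends continuously on~\(c\), and
  the orthogonal complement of \(\delta_0\otimes1\) is invariant under
  all \(\pi_c(\E_n)\).  So \([\pi_c,\delta_0\otimes1]\) is independent
  of~\(c\).  For \(c=1\), the submodule \(\delta_0\otimes\Toep^+\)
  reduces~\(\pi_1\) and carries the identity representation.  Thus
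  \([\pi_0,\delta_0\otimes1]=1_{\Toep^+}\).

  Now let \(\pi\defeq(S\otimes1)\oplus\pi_0\) and
  \[
    v_t\defeq\bigl(\cos(t)\,1\otimes1,\ \sin(t)\,\delta_0\otimes1\bigr)
    \qquad\text{for }0\le t\le\pi/2.
  \]
  Then \(\pi(a)v_t=v_ta\) for \(a\in A\), and \(\pi(x)^*v_t=0\) for
  \(x\in\E_n\) with \(n\ge1\).  So the orthogonal complement of~\(v_t\)
  is invariant under all \(\pi(\E_n)\).  Hence \([\pi,v_t]\) is defined
  and independent of~\(t\).  At the two endpoints, it is
  \(\iota_*\beta\) and \([\pi_0,\delta_0\otimes1]\), respectively.
\end{proof}

\section{Covariance algebras and circle actions}
\label{sec:covariance}

Throughout this section, \(\E\) is a partial product system and~\(H\) is
a gauge-invariant ideal in~\(\Toep\) with \(H\cap A=0\).  We study the
K-theory of \(\CP\defeq\Toep/H\).  Any gauge-invariant quotient
of~\(\Toep\) has this form after~\(A\) is replaced by a quotient (see
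\cite[Lemma~5.1]{MM}).

The algebra~\(\Toep\) is the closed linear span of the subspaces
\(\E_m\E_k^*\).  We identify \(\Comp(\E_k)\) with the closed linear span
of \(\E_k\E_k^*\).  By \cite[Theorem~4.5]{MM}, the sum
\(\Toep_{0,n}\defeq\sum_{k=0}^n\Comp(\E_k)\) is direct and is a
\(\Cst\)-subalgebra, and the union of these subalgebras is dense in the
fixed-point algebra~\(\Toep_0\).  Compression to \(\E_0\subseteq\F\)
defines a gauge-invariant conditional expectation
\(\varepsilon\colon\Toep\to A\).  It is multiplicative on~\(\Toep_0\) and
vanishes on \(\E_m\Toep\) and \(\Toep\E_m^*\) for \(m\ge1\).  Define
\[
  Q_n\defeq H\cap\Toep_{0,n},\qquad
  J_n\defeq\varepsilon(Q_n)
  =A\cap\Bigl(H+\sum_{k=1}^n\Comp(\E_k)\Bigr).
\]
The~\(J_n\) form an increasing sequence of ideals in~\(A\) with \(J_0=0\).
The closure of their union is the covariance ideal of~\cite{MM}.
Let~\(H_n\) be the ideal in~\(\Toep\) generated by~\(Q_n\).

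\begin{proposition}
  \label{pro:layers}
  We have \(H_0=0\), and \(\bigcup H_n\) is dense in~\(H\).  For
  \(n\ge1\), the image of~\(Q_n\) in \(H_n/H_{n-1}\) is a full hereditary
  subalgebra, and~\(\varepsilon\) identifies it with \(J_n/J_{n-1}\).
\end{proposition}

\begin{proof}
  We have \(Q_0=H\cap A=0\).  A gauge-invariant ideal is generated by its
  intersection with~\(\Toep_0\), and \(H\cap\Toep_0\) is the closure of
  \(\bigcup Q_n\).  This proves the first statement.

  The relations \eqref{eq:weak_rep} and~\eqref{eq:rep} show that
  \(\E_m^*\Comp(\E_k)\E_m\) is contained in \(\Comp(\E_{k-m})\) for
  \(k\ge m\) and in~\(A\) for \(k\le m\).  Therefore,
  \begin{equation}
    \label{eq:lower}
    \E_m^*Q_n\E_m\subseteq Q_{\max\{n-m,0\}}.
  \end{equation}
  Let \(n,m\ge1\), \(h\in Q_n\) and \(x\in\E_m\).  Then
  \(x^*h^*hx\in Q_{n-1}\), so that \(hx\in H_{n-1}\).  That is,
  \begin{equation}
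    \label{eq:kill}
    Q_n\E_m\subseteq H_{n-1},\qquad \E_m^*Q_n\subseteq H_{n-1}
    \qquad\text{for }m\ge1.
  \end{equation}
  Hence \(Q_n\E_m\E_k^*Q_n\subseteq H_{n-1}\) unless \(m=k=0\).  And
  \(Q_nAQ_n\subseteq Q_n\).  So the image of~\(Q_n\) in \(\Toep/H_{n-1}\)
  is hereditary.  It is full in \(H_n/H_{n-1}\) by definition.

  It remains to show that \(h\in Q_n\) belongs to~\(H_{n-1}\) if and only
  if \(\varepsilon(h)\in J_{n-1}\).  The ideal~\(H_{n-1}\) is the closed
  linear span of products \(xy^*h'zw^*\) with \(h'\in Q_{n-1}\) and
  \(x,y,z,w\in\bigcup\E_m\).  The map~\(\varepsilon\) kills such a
  product unless \(x,w\in A\) and \(y,z\) have the same degree.  In that
  case, the product belongs to~\(Q_{n-1}\) by~\eqref{eq:lower}.  So
  \(\varepsilon(H_{n-1})\subseteq J_{n-1}\).  Conversely, let
  \(\varepsilon(h)\in J_{n-1}\).  After subtracting an element
  of~\(Q_{n-1}\), we may assume \(\varepsilon(h)=0\).  Then
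  \(h\in\sum_{k=1}^n\Comp(\E_k)\).  So \(h^*h\in H_{n-1}\)
  by~\eqref{eq:kill}, and hence \(h\in H_{n-1}\).
\end{proof}

\begin{theorem}
  \label{the:covariance}
  There is a cyclic exact sequence
  \[
    \dotsb\to\K_i(H)\xrightarrow{\kappa}\K_i(A)\to\K_i(\CP)
    \to\K_{i-1}(H)\to\dotsb,
  \]
  where the second map is induced by the inclusion.  The ideal~\(J_1\)
  acts on~\(\E_1\) by compact operators and so defines a map
  \([\E_1]\colon\K_*(J_1)\to\K_*(A)\).  On
  \(\K_*(H_1)\cong\K_*(J_1)\), the map~\(\kappa\) induces
  \(\iota_*-[\E_1]\), where \(\iota\colon J_1\to A\) is the inclusion.
\end{theorem}

\begin{proof}
  Take the exact sequence for the ideal~\(H\) in~\(\Toep\) and use
  Proposition~\ref{pro:Toeplitz_K}.  Let \(a-k\in Q_1\) with \(a\in A\),
  \(k\in\Comp(\E_1)\).  If \(x\in\E_1\), then \((a-k)x\) belongs to
  \(H\cap\E_1\), which is zero because \(H\cap A=0\).  So~\(k\) is the
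  operator~\(\vartheta(a)\) by which~\(a\) acts on~\(\E_1\).  Thus the
  isomorphism \(J_1\cong Q_1\) is \(a\mapsto a-\vartheta(a)\).  This
  \(^*\)-homomorphism is orthogonal to
  \(\vartheta\colon J_1\to\Comp(\E_1)\subseteq\Toep\), and their sum
  is~\(\iota\).  The inclusions of \(A\) and \(\Comp(\E_1)\)
  into~\(\Toep\) are the diagonal corners of a \(^*\)-homomorphism
  \(\Comp(A\oplus\E_1)\to\Mat_2(\Toep)\).  So~\(\vartheta\) induces
  \([\E_1]\) when we identify \(\K_*(\Toep)\) with \(\K_*(A)\).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:circle}}]
  The spaces \(\E_n\defeq B_n\) for \(n\in\N\) form a partial product
  system by \cite[Proposition~3.4]{MM}.  Their inclusions into~\(B\)
  induce an equivariant surjection \(\Toep\to B\).  Its kernel~\(H\)
  satisfies \(H\cap B_0=0\), and the two definitions of~\(J_n\) agree.
  So Proposition~\ref{pro:layers} and Theorem~\ref{the:covariance} apply.

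  The algebra~\(B\) acts on the Hilbert \(B_0\)-module
  \(\bigoplus_{n\in\Z}B_n\) by left multiplication.  Compression
  to~\(\F\) is a completely positive contraction.  It maps \(b\)
  to~\(S_n(b)\) and \(b^*\) to~\(S_n(b)^*\) for \(b\in B_n\), \(n\in\N\).
  So it is a section for \(\Toep\to B\).  Thus the extension is
  semisplit.  Now Proposition~\ref{pro:Toeplitz_KK} gives the sequences
  in KK-theory.
\end{proof}

The boundary maps between the layers of~\(H\) may differ from those
between the layers of the covariance ideal.  So Pimsner's sequence fails
in its usual form:

\begin{example}
  Let~\(\Z\) act on \([-1,1]\) through \(t\mapsto-t\).  Let~\(B\) be the
  hereditary subalgebra of \(\Cont([-1,1])\rtimes\Z\) generated by
  \(A\defeq\Cont_0((-1,1])\), with the dual circle action.  Then
  \(B_0=A\), \(J_1=\Cont_0((-1,1))\), and \(J_n=A\) for \(n\ge2\).  So
  both the coefficient algebra and the covariance ideal are contractible.
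  The subalgebra~\(B\) is full, however, and \([-1,1]\) is equivariantly
  contractible.  So \(\K_*(B)\cong\K_*(\Cont(\T))\) is~\(\Z\) in both
  degrees.  The layers of~\(H\) have the non-zero K-groups
  \(\K_1(J_1)\cong\Z\) and \(\K_0(J_2/J_1)\cong\Z\).  The boundary map
  between them is invertible for~\(J_2\) and vanishes for~\(H\).
\end{example}

Some consequences do not depend on these boundary maps.  If \(\K_*(D)\)
is finitely generated, let \(\chi(D)\defeq\rank\K_0(D)-\rank\K_1(D)\).

\begin{corollary}
  Assume that \(J_n=J_N\) for all \(n\ge N\) and that \(A\) and
  all~\(J_n\) have finitely generated K-theory.  Then so has~\(\CP\), and
  \(\chi(\CP)=\chi(A/J_N)\).
\end{corollary}

\begin{proof}
  Proposition~\ref{pro:layers} gives \(H=H_N\).  Finite generation passes
  from two terms in an extension to the third, and~\(\chi\) is additive.
  So \(\chi(H)=\sum_{n=1}^N\chi(J_n/J_{n-1})=\chi(J_N)\) and
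  \(\chi(\CP)=\chi(A)-\chi(H)=\chi(A/J_N)\).
\end{proof}

For a circle action on a compact space~\(X\), this is the classical
formula \(\chi(X)=\chi(X^\T)\).

\section{Amalgamated free products}
\label{sec:amalgam}

In this section, we prove Theorem~\ref{the:Cuntz}.  The algebra
\((A_1\oplus B)*_BA_2\) will play the role of the Toeplitz algebra.  It
has the two quotients \(A_1*_BA_2\) and~\(A_2\).  We compute the K-theory
of both kernels with the Oka principle.

The full amalgamated free product is the pushout in the category of
\(\Cst\)-algebras.  So a representation of \(A_1*_BA_2\) is a pair of
representations of \(A_1\) and~\(A_2\) on the same Hilbert space that
agree on~\(B\).  We will use that any representation of a
\(\Cst\)-subalgebra is a subrepresentation of the restriction of some
representation of the ambient algebra \cite[2.10.2]{Dixmier}.  For a
unital inclusion and a unital representation, the larger representation
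may be chosen unital.  The following lemma is the argument by which
Blackadar~\cite{Blackadar:Weak} shows that the factors embed into an
amalgamated free product.  Here ``extends'' means that the Hilbert space
stays the same.

\begin{lemma}
  \label{lem:zigzag}
  Let \(B\subseteq X\) and \(B\subseteq Y\) be unital inclusions of
  \(\Cst\)-algebras and let~\(M\) be a unital representation of~\(B\).
  There is a unital representation~\(Z\) of~\(B\) such that \(M\oplus Z\)
  extends to~\(X\) and~\(Z\) extends to~\(Y\).
\end{lemma}

\begin{proof}
  Let \(M_0\defeq M\).  Recursively, choose a unital
  representation~\(M_{i+1}\) of~\(B\) such that \(M_i\oplus M_{i+1}\)
  extends to~\(X\) for even~\(i\) and to~\(Y\) for odd~\(i\).  Take
  \(Z\defeq\bigoplus_{i\ge1}M_i\).
\end{proof}

\begin{proposition}
  \label{pro:corner}
  Let \(B\subseteq C_1\), \(B\subseteq C_2\) and \(B\subseteq A\) be
  unital inclusions of \(\Cst\)-algebras.  Embed~\(B\) diagonally into
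  \(C\defeq C_1\oplus C_2\).  Let~\(I\) be the kernel of the canonical
  map \(C*_BA\to C_2*_BA\).  Then the canonical map \(C_1\to I\) is a
  K-equivalence.
\end{proposition}

\begin{proof}
  Let \(R\defeq C*_BA\) and let~\(p\) be the image in~\(R\) of the unit
  of~\(C_1\).  The universal properties show that~\(I\) is the ideal
  generated by~\(p\).  So \(pRp\) is a full corner in~\(I\), and it
  suffices to treat \(C_1\to pRp\).  We view representations of~\(C_2\)
  as representations of~\(C\) that vanish on~\(C_1\).

  The map \(C_1\to pRp\) is injective.  Indeed, let~\(M\) be a faithful
  unital representation of~\(C_1\).  Choose~\(Z\) by
  Lemma~\ref{lem:zigzag} so that \(M\oplus Z\) extends to~\(A\) and~\(Z\)
  extends to~\(C_2\).  Then \(M\oplus Z\) is a representation of~\(R\)
  that is faithful on~\(C_1\).

  Next we filter \(pRp\).  For \(k\ge-1\), let \(R_k\defeq A\) if~\(k\)
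  is even and \(R_k\defeq C\) if~\(k\) is odd.  Define subspaces
  of~\(Rp\) by
  \[
    N_0\defeq Cp=C_1,\qquad
    N_{k+1}\defeq\operatorname{span}R_kN_k.
  \]
  They increase, \(N_k\) is a left \(R_{k-1}\)-module, and their union is
  dense in~\(Rp\).  Let~\(D_k\) be the \(\Cst\)-algebra generated by
  \(N_k^*N_k\).  These algebras increase and have the common unit~\(p\).
  We have \(D_0=C_1\), and \(\bigcup D_k\) is dense in \(pRp\) because
  \(pN_k\subseteq D_k\).  We are going to show that
  \(D_k\subseteq D_{k+1}\) has the compression property for
  \[
    \Gen\defeq D_k\cup N_{k+1}^*N_{k+1}.
  \]
  Then Theorem~\ref{the:Oka} and the continuity of K-theory finish the
  proof.

  Take a unital representation of~\(D_{k+1}\) and a closed
  \(D_k\)-invariant subspace~\(L\) in it.  We embed this representation
  into the restriction of a representation~\(\pi\) of~\(R\), which we may
  assume unital.  This does not change the compressions to~\(L\).
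  Let~\(L_j\) be the closed linear span of \(\pi(N_j)L\).  Then
  \[
    L=L_0\subseteq L_1\subseteq L_2\subseteq\dotsb,
  \]
  and~\(L_j\) is invariant under~\(R_{j-1}\).  In particular, all~\(L_j\)
  are invariant under~\(B\).  So \(M\defeq L_{k+1}\ominus L_k\) is a
  unital representation of~\(B\).  Apply Lemma~\ref{lem:zigzag} to \(A\)
  and~\(C_2\), in the order dictated by the parity of~\(k\).  This
  gives~\(Z\) such that \(M\oplus Z\) extends to~\(R_{k-1}\) and~\(Z\)
  extends to~\(R_k\), where the extension to~\(C\) vanishes on~\(C_1\).
  Let
  \[
    \Hils'\defeq L_{k+1}\oplus Z=L_k\oplus(M\oplus Z).
  \]
  We let~\(R_k\) act diagonally for the first decomposition,
  using~\(\pi\) on~\(L_{k+1}\).  We let~\(R_{k-1}\) act diagonally for
  the second decomposition, using~\(\pi\) on~\(L_k\).  These actions
  agree on~\(B\).  So they define a representation~\(\pi'\) of~\(R\)
  on~\(\Hils'\).

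  We claim that \(\pi'(p)\Hils'=L\).  Let~\(j\) be the even number in
  \(\{k,k+1\}\).  By construction, \(C\) acts on~\(L_j\) through~\(\pi\),
  and~\(p\) acts by zero on \(\Hils'\ominus L_j\).  So \(\pi'(p)\Hils'\)
  is the closed linear span of \(\pi(pN_j)L\).  If \(j=k\), then
  \(pN_j\subseteq D_k\).  If \(j=k+1\), then \(pN_j\) is spanned by
  \(pCN_k=N_0^*N_k\), so that again \(pN_j\subseteq D_k\).  Since
  \(p\in pN_j\) and~\(L\) is \(D_k\)-invariant, the claim follows.

  Thus~\(\pi'\) restricts to a representation of \(pRp\) on~\(L\), and
  hence to a representation~\(\pi_L\) of~\(D_{k+1}\).  The
  representations \(\pi\) and~\(\pi'\) have the same effect when an
  element of \(A\) or~\(C\) is applied to a vector in~\(L_k\).  An
  induction over \(j=0,\dotsc,k+1\) now gives \(\pi'(x)\xi=\pi(x)\xi\)
  for all \(x\in N_j\), \(\xi\in L\).  So
  \[
    \braket{\eta}{\pi_L(y^*x)\xi}
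    =\braket{\pi(y)\eta}{\pi(x)\xi}
    =\braket{\eta}{\pi(y^*x)\xi}
  \]
  for \(x,y\in N_{k+1}\) and \(\xi,\eta\in L\).  This
  is~\eqref{eq:compression} for \(s\in N_{k+1}^*N_{k+1}\).  On~\(D_k\),
  both sides of~\eqref{eq:compression} are representations.  They agree
  on the generating set \(N_k^*N_k\) and hence on all of~\(D_k\).  This
  proves the compression property.
\end{proof}

Given inclusions \(B\subseteq A_1\) and \(B\subseteq A_2\), let
\(\Cone_B(A_1,A_2)\) be the \(\Cst\)-algebra of triples
\[
  (f_1,b,f_2)\in\Cont_0((-1,0],A_1)\oplus B\oplus\Cont_0([0,1),A_2)
  \quad\text{with }f_1(0)=b=f_2(0).
\]
This is the mapping cone of \(B\to A_1\oplus A_2\).  As in
\cite{Germain:Amalgamated,Thomsen}, we concatenate \(f_1\) and~\(f_2\) to
get a natural \(^*\)-homomorphism
\[
  j\colon\Cone_B(A_1,A_2)\to\Cont_0((-1,1),A_1*_BA_2).
\]

\begin{theorem}
  \label{the:cone}
  The map~\(j\) is a K-equivalence.
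\end{theorem}

\begin{proof}
  First let both inclusions be unital.  We fix \(B\subseteq A_2\) and
  write~\(j_{A_1}\) for~\(j\).  Let \(C=C_1\oplus C_2\) and~\(I\) be as
  in Proposition~\ref{pro:corner}, with \(A=A_2\).  There are
  extensions
  \begin{gather*}
    \Cont_0((-1,0),C_1)\rightarrowtail\Cone_B(C,A_2)
    \twoheadrightarrow\Cone_B(C_2,A_2),\\
    \Cont_0((-1,1),I)\rightarrowtail\Cont_0((-1,1),C*_BA_2)
    \twoheadrightarrow\Cont_0((-1,1),C_2*_BA_2).
  \end{gather*}
  The maps \(j_C\) and~\(j_{C_2}\) give a morphism from the first to the
  second.  On the kernels, it is the tensor product of the homotopy
  equivalence \(\Cont_0((-1,0))\to\Cont_0((-1,1))\) and the map
  \(C_1\to I\).  This is a K-equivalence by Proposition~\ref{pro:corner}.
  By the Five Lemma, \(j_{C_1\oplus C_2}\) is a K-equivalence if and only
  if~\(j_{C_2}\) is.  We use this for both summands of \(A_1\oplus B\).
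  It follows that~\(j_{A_1}\) is a K-equivalence if and only if~\(j_B\)
  is.

  We have \(B*_BA_2=A_2\).  The ideal \(\Cont_0((0,1),A_2)\) in
  \(\Cone_B(B,A_2)\) has the contractible quotient
  \(\Cont_0((-1,0],B)\).  The restriction of~\(j_B\) to this ideal is a
  homotopy equivalence.  So~\(j_B\) is a K-equivalence, and then so
  is~\(j_{A_1}\).

  In general, the inclusions \(B^+\subseteq A_k^+\) are unital and
  \(A_1^+*_{B^+}A_2^+\cong(A_1*_BA_2)^+\).  The domain and the target
  of~\(j\) for these unital inclusions are extensions of
  \(\Cont_0((-1,1))\) by the original domain and target.  The induced map
  on the quotients is the identity.  So the Five Lemma reduces the
  general case to the unital one.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:Cuntz}}]
  Take the exact sequence for the extension
  \begin{equation}
    \label{eq:cone_extension}
    \Cont_0((-1,0),A_1)\oplus\Cont_0((0,1),A_2)\rightarrowtail
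    \Cone_B(A_1,A_2)\twoheadrightarrow B.
  \end{equation}
  Its boundary map is \((\iota_{1*},-\iota_{2*})\) up to an overall sign
  because the two intervals are attached at opposite ends.
  Theorem~\ref{the:cone} identifies \(\K_{i+1}(\Cone_B(A_1,A_2))\) with
  \(\K_i(A_1*_BA_2)\).  Then the inclusion of the ideal induces the sum
  of the canonical maps.
\end{proof}

We also get a Pimsner--Voiculescu sequence for an isomorphism between two
arbitrary unital subalgebras.

\begin{corollary}
  Let \(\iota,\theta\colon B\to A\) be unital, injective
  \(^*\)-homomorphisms.  Let~\(D\) be the universal unital
  \(\Cst\)-algebra generated by a unital copy of~\(A\) and a
  unitary~\(u\) with \(u\iota(b)u^*=\theta(b)\) for all \(b\in B\).
  There is a cyclic exact sequence
  \[
    \dotsb\to\K_i(B)\xrightarrow{\theta_*-\iota_*}\K_i(A)\to\K_i(D)
    \to\K_{i-1}(B)\to\dotsb.
  \]
\end{corollary}

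\begin{proof}
  We follow Ueda~\cite{Ueda}.  Embed \(B\oplus B\) into \(\Mat_2(A)\) by
  \(\diag(\iota,\theta)\) and into \(\Mat_2(B)\) as the diagonal.  The
  universal properties give
  \(\Mat_2(A)*_{B\oplus B}\Mat_2(B)\cong\Mat_2(D)\), where the matrix
  unit \(e_{21}\in\Mat_2(B)\) goes to \(ue_{21}\).  The first two maps in
  Theorem~\ref{the:Cuntz} send \((x,y)\) to
  \((\iota_*x+\theta_*y,-x-y)\) and \((a,b)\) to the image of
  \(a+\iota_*b\).  In the coordinates \((y,x+y)\) and
  \((a+\iota_*b,b)\), the first map becomes
  \((\theta_*-\iota_*)\oplus(-\id)\).  Now cancel the second summand.
\end{proof}

\subsection{Failure of the bivariant statement}
\label{sec:failure}

The bivariant form of Cuntz's conjecture says that~\(j\) is a
KK-equivalence for separable algebras.  This would persist after taking
maximal tensor products.  But these may turn \(B\to A_k\) into a map that
is not injective.  We use Theorem~\ref{the:cone} to derive a
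contradiction from this.

Let~\(\Gamma\) be a cocompact lattice in \(\mathrm{Sp}(n,1)\) for some
\(n\ge2\), and let \(\partial\Gamma\) be its Gromov boundary.  Let
\[
  B\defeq\Cst_{\mathrm r}(\Gamma)\subseteq
  A\defeq\Cont(\partial\Gamma)\rtimes_{\mathrm r}\Gamma.
\]
The algebra~\(A\) is separable and unital.  It is nuclear because the
boundary action of a hyperbolic group is amenable (see
\cite[Section~5.3]{BO}).  Skandalis \cite[Section~4]{Skandalis} showed
that the quotient map
\begin{equation}
  \label{eq:Skandalis}
  B\otimes_{\max}B\to B\otimes_{\min}B
\end{equation}
is not a K-equivalence.  Namely, its kernel contains the image of the
Kazhdan projection under the diagonal representation of~\(\Gamma\).  The
left and right regular representations map the kernel into
\(\Comp(\ell^2\Gamma)\) and do not kill this projection.  So the kernel
has non-zero~\(\K_0\).

\begin{theorem}
  \label{the:failure}
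  For these algebras, the map
  \(j\colon\Cone_B(A,A)\to\Cont_0((-1,1),A*_BA)\) is not invertible in
  E-theory.  In particular, it is not a KK-equivalence.
\end{theorem}

\begin{proof}
  Assume that~\(j\) is invertible in E-theory.  The functor
  \(\K_*({-}\otimes_{\max}B)\) is stable, homotopy invariant and
  half-exact.  So it factors through E-theory (see
  \cite[Section~25.6]{Blackadar:K}).  Hence \(j\otimes_{\max}\id_B\) is a
  K-equivalence.

  Let \(A'\defeq A\otimes_{\max}B=A\otimes_{\min}B\) and
  \(B'\defeq B\otimes_{\min}B\subseteq A'\).  Two representations
  of~\(A'\) agree on~\(B'\) if and only if they agree on \(B\otimes1\)
  and \(1\otimes B\).  So a unital representation of \(A'*_{B'}A'\) is
  the same as a commuting pair of unital representations of \(A*_BA\)
  and~\(B\).  That is,
  \[
    A'*_{B'}A'\cong(A*_BA)\otimes_{\max}B.
  \]
  With this identification, \(j\otimes_{\max}\id_B\) is the composite of
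  the canonical map
  \[
    \varrho\colon\Cone_B(A,A)\otimes_{\max}B\to\Cone_{B'}(A',A')
  \]
  and the map~\(j\) for \(B'\subseteq A'\).  The latter is a
  K-equivalence by Theorem~\ref{the:cone}.  So~\(\varrho\) is one as
  well.

  The maximal tensor product of~\eqref{eq:cone_extension} with~\(B\) is
  again an extension, and~\(\varrho\) maps it to the
  extension~\eqref{eq:cone_extension} for \(B'\subseteq A'\).  The map on
  the ideals is an isomorphism, and the map on the quotients
  is~\eqref{eq:Skandalis}.  By the Five Lemma, \eqref{eq:Skandalis} is a
  K-equivalence.  This contradicts the theorem of Skandalis.
\end{proof}

\end{document}
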